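\documentclass[12pt]{amsart}
\usepackage{amsfonts, amssymb, amsthm, amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{conj}[equation]{Conjecture}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\even}{\mathrm{even}}

\begin{document}

\title[Products of Eigenforms and Central $L$-values]{Products of Eigenforms and Non-vanishing of Triple Product $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $L(1/2,f\times g\times h)\neq 0$ for a positive proportion of all triples of cuspidal Hecke eigenforms of full level, ordered by the largest weight. We also treat the thin family in which the weight of $h$ is that of $fg$. For most weights and every $g$ of at most half that weight, the product $fg$ involves a positive proportion of all eigenforms $h$, for a positive proportion of $f$. The results are unconditional and the proofs are $2$-adic.
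\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Delta$ be the discriminant form, and let $h_\pm=q+(540\pm12\sqrt{144169})q^2+\cdots$ be the two cuspidal eigenforms of weight $24$ on $SL_2(\Z)$. Both are needed to express the square of $\Delta$:
\[
\Delta^2=\frac{h_+-h_-}{24\sqrt{144169}}.
\]
In general, let $H_k$ be the basis of normalized Hecke eigenforms of $S_k=S_k(SL_2(\Z))$, and put $d_k=\#H_k=k/12+O(1)$ for even $k$. For $f\in H_k$ and $g\in H_\ell$ we have
\begin{equation}\label{eq-exp}
fg=\sum_{h\in H_{k+\ell}}\frac{\langle fg,h\rangle}{\langle h,h\rangle}\,h,
\end{equation}
and we denote by $N(fg)$ the number of nonzero terms. By work of Harris and Kudla \cite{HK}, each nonzero term gives a nonzero central value $L(1/2,f\times g\times h)$ of the triple product $L$-function, which has degree $8$. The root number is $+1$ here, so one expects $N(fg)$ to be comparable to $d_{k+\ell}$.

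Duke \cite{Duke} and Ghate \cite{Ghate} determined when a product of two eigenforms is a single eigenform, and Lanphier and Takloo-Bighash \cite{LT} treated Rankin--Cohen brackets. In the identities of Duke and Ghate one factor is an Eisenstein series, so that Rankin's method applies. Much less is known for two cusp forms. Bao \cite{Bao} studied the expansion of $f^2$ assuming Maeda's conjecture. Assuming the generalized Riemann hypothesis and the generalized Ramanujan conjecture, Huang \cite{Huang1} showed that for $f\neq g$ at least $(k+\ell)^{1-o(1)}$ of the above central values are nonzero. This falls short of a positive proportion. He later derived an unconditional non-vanishing result from averaged estimates for the first moment \cite{Huang2}. In weight $2$ and prime level $p$, Feigon and Whitehouse \cite{FW} obtained, for each $h$, non-vanishing for $\gg p^{3/4-\epsilon}$ of the $\asymp p^2$ pairs $(f,g)$. For $L$-functions of degree $2$, Jin \cite{Jin} and Xue \cite{Xue} have recently proved strong non-vanishing theorems by reducing forms of half-integral weight modulo $2$.

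We show that $N(fg)$ has the expected order of magnitude for a positive proportion of the products. The form $g$ is arbitrary: it may be fixed, or it may vary with the weight.

\begin{Thm}\label{main1}
For every $\epsilon>0$ there are a constant $c>0$ and a set $\mathcal W$ of even integers, of lower density at least $1-\epsilon$ among the positive even integers, with the following property. If $m\in\mathcal W$, $m=k+\ell$ with $k\geq \ell$, and $g\in H_\ell$, then
\[
\#\{f\in H_k\colon N(fg)\geq c\,d_m\}\geq \frac{d_k}{24}.
\]
In particular, $L(1/2,f\times g\times h)\neq0$ for at least $c\,d_kd_m/24$ of the pairs $(f,h)\in H_k\times H_m$.
\end{Thm}

Replacing products by Rankin--Cohen brackets, we obtain a positive proportion in the family of \emph{all} triples.

\begin{Thm}\label{main2}
There is a constant $c>0$ such that, for all large $K$, one has $L(1/2,f\times g\times h)\neq 0$ for a proportion at least $c$ of the triples $(f,g,h)$ of normalized cuspidal eigenforms on $SL_2(\Z)$ of weights at most $K$.
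\end{Thm}

No moment of $L$-functions is computed. Fix $g$ and $h$, and suppose that $\langle fg,h\rangle\neq0$ for only $R$ forms $f$. These forms are killed by a polynomial of degree $R$ in the Hecke operator $T_3$. We show that on a Banach space of $2$-adic forms supported on odd powers of $q$, a normalization of $T_3$ is congruent to a shift. Every nonzero polynomial in $T_3$ is therefore surjective on that space. If $R$ is small compared with $k$, it follows that the projection onto $h$ nearly vanishes on all sufficiently overconvergent forms. This is incompatible with the Hecke relation at $2$ when $h$ has small $2$-adic slope. Finally we prove that, in most weights, a positive proportion of the forms $h$ have small slope.

Several ingredients have precedents. Applying a finite slope projector to a product with a depleted form is the usual construction of $p$-adic triple product $L$-functions; see \cite{DR}. The shift is a characteristic zero relative of the description of $T_3$ and $T_5$ modulo $2$ by Nicolas and Serre \cite{NS}, and the analyticity of Hecke actions on overconvergent forms is due to Pan \cite{Pan}. The explicit matrix of $U_2$ is of the kind used by Buzzard and Calegari \cite{BC}. Our bound for slopes follows the idea, due to Wan \cite{Wan} and to Liu, Wan and Xiao \cite{LWX}, of controlling a Newton polygon through a classical weight and the Atkin--Lehner involution.

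Sections 2 and 3 contain the notation and the $2$-adic spaces. In Section 4 we compute $T_3$ and state the two results on which the paper rests, Theorems \ref{thmA} and \ref{thmB}. They are proved in Sections 5 and 6. Theorems \ref{main1} and \ref{main2} are deduced in Section 7, and Section 8 records what remains open.

\section{Preliminaries}

All weights are even. We write $f=\sum a_f(n)q^n$ with $q=e^{2\pi iz}$, and $\theta=q\,d/dq$. On $q$-series of weight $k$ we have the operators
\[
Uf=\sum a_f(2n)q^n,\qquad Vf=\sum a_f(n)q^{2n},
\]
\[
T_3f=\sum\bigl(a_f(3n)+3^{k-1}a_f(n/3)\bigr)q^n.
\]
We split $f=f^{\odd}+f^{\even}$ according to the parity of $n$. The operator $T_3$ respects this splitting.

The $j$-th Rankin--Cohen bracket of series of weights $k$ and $\ell$ is
\begin{equation}\label{eq-RC}
[f,g]_j=\sum_{i=0}^j(-1)^i\binom{k+j-1}{j-i}\binom{\ell+j-1}{i}\theta^if\cdot\theta^{j-i}g .
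\end{equation}
It maps $S_k\times S_\ell$ to $S_{k+\ell+2j}$, and $[f,g]_0=fg$. The following is the only fact about $L$-functions that we use.

\begin{Thm}[{\cite{HK}, \cite{Ichino}}]\label{HK}
Let $f\in H_k$, $g\in H_\ell$ and $h\in H_{k+\ell+2j}$. If $\langle [f,g]_j,h\rangle\neq0$, then $L(1/2,f\times g\times h)\neq0$.
\end{Thm}

Indeed, \eqref{eq-RC} is unchanged when $\theta$ is replaced by the Maass--Shimura operator \cite[\S5.2]{Zagier123}. The hypothesis thus implies that integration over $PGL_2(\Q)\backslash PGL_2(\mathbb A)$ is a nonzero trilinear form on the three automorphic representations. By the cited results, this forces the central value to be nonzero.

Fix an embedding $\overline\Q\subset\overline\Q_2$, and let $v$ be the valuation with $v(2)=1$. The \emph{slope} of $h\in H_m$ is
\[
\sigma(h)=v(a_h(2))\geq 0.
\]
We take coefficients in a finite extension $\mathcal K$ of $\Q_2$ containing the coefficients of all eigenforms of the weights under discussion. Its ring of integers is $\OO$, and $\varpi$ is a uniformizer. We shall use that $v(n!)\leq n-1$ for $n\geq1$, and that $v\bigl(\binom nj\bigr)\leq\log_2n$ for $0\leq j\leq n$. A binomial coefficient with negative lower entry is zero.

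By Atkin--Lehner theory, $S_m(\Gamma_0(2))$ is the direct sum of its new subspace and the planes spanned by $h$ and $Vh$, for $h\in H_m$. All summands are stable under $U$. The eigenvalues of $U$ on the new subspace are $\pm2^{m/2-1}$. On the plane of $h$, the two eigenvalues have sum $a_h(2)$ and product $2^{m-1}$.

\section{Overconvergent Modular Forms}

We work throughout with explicit $q$-series. Write $\eta_d=\eta(dz)$ and put
\[
e=\frac{\eta_1^2}{\eta_2},\quad t=\frac{\eta_2^{24}}{\eta_1^{24}},\quad \xi=\frac{\eta_4^8}{\eta_1^8},\quad
\tau=\frac{\eta_4^{12}}{\eta_2^{12}},\quad w=V(e^4),\quad \omega=\frac{e^4}{w}.
\]
Then $w$ is an even series, $\tau=q+12q^3+\cdots$ is an odd series, and $\tau^2=Vt$. Jacobi's quartic identity reads $1+16\xi=\eta_2^{24}\eta_1^{-16}\eta_4^{-8}=\omega^{-2}$. Comparing eta quotients gives $\tau=\xi\omega$ and $t=\xi\omega^{-2}$. With $\rho=\sqrt{1+64\tau^2}\in\Z[[16\tau^2]]$, we obtain
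\begin{equation}\label{eq-omega}
\omega^{\pm1}=\rho\mp8\tau,\qquad t=\tau\omega^{-3}.
\end{equation}
Let $E_k$ be the Eisenstein series with constant term $1$, and put $G=2VE_2-E_2=\theta t/t$. We have the classical identities
\begin{equation}\label{eq-classical}
\begin{aligned}
G&=e^4(1+32\xi)=e^4\sqrt{1+64t},&\quad \Delta&=e^{24}t,\\
E_4&=e^8(1+256t),& E_6&=e^8G\,(1-512t).
\end{aligned}
\end{equation}
In particular $VG=w\rho$ and $\theta\tau=w\rho\tau$. If $k=4\mu+2\delta\geq 8$ with $\delta\in\{0,1\}$, then $S_k(\Gamma_0(2))$ has the basis
\begin{equation}\label{eq-basis}
b_n=G^\delta e^{8\mu}t^n,\qquad 1\leq n\leq\mu-1.
\end{equation}

In weight $k$ we set
\[
\ve_n=w^{k/2}\tau^n=q^n+\cdots\qquad(n\geq1),
\]
the weight being clear from the context. For $0\leq r<2$, let $\M_k(r)$ be the Banach space of series $\varphi=\sum_{n\geq1}c_n\ve_n$ with $c_n\in\mathcal K$ and $v(c_n)-rn\to\infty$. Its valuation is
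\[
v_r(\varphi)=\min_n\,(v(c_n)-rn).
\]
The Fourier coefficients are continuous on $\M_k(r)$. Let $\Omega$ be the multiplicative group $1+4\tau\Z[[4\tau]]$. It contains $\omega$ and $\rho$, and it acts on each $\M_k(r)$ by isometries. By \eqref{eq-omega},
\begin{equation}\label{eq-U}
U\ve_{2n-1}=0,\qquad U\ve_{2n}=e^{2k}t^n=\ve_n\,\omega^{k/2-3n}\in\ve_n\Omega .
\end{equation}
Hence $U$ maps $\M_k(1/2)$ to $\M_k(1)$, and $v_1(U\varphi)\geq v_{1/2}(\varphi)$.

\begin{Lem}\label{trunc}
Let $S$ be $S_k$ or $S_k(\Gamma_0(2))$, and let $d=\dim S$. Then $S\subset\M_k(r)$. For $\varphi\in\M_k(r)$ there is a unique $\pi\varphi\in S$ with $\varphi-\pi\varphi=O(q^{d+1})$, and $v_r(\pi\varphi)\geq v_r(\varphi)$. If $\varphi\in\M_k(1)$, then
\[
v_{1/2}(\varphi-\pi\varphi)\geq v_1(\varphi)+\frac{d+1}{2}.
\]
\end{Lem}

\begin{proof}
The space $S_k$ has a basis consisting of one monomial $\Delta^nE_4^aE_6^b$ for each $1\leq n\leq d$. For $S_k(\Gamma_0(2))$ we use \eqref{eq-basis}. In both cases the $n$-th basis element lies in $\ve_n\Omega$, by \eqref{eq-omega} and \eqref{eq-classical}. We remove the coefficients of $\ve_1,\dots,\ve_d$ from $\varphi$ one at a time by subtracting multiples of these elements. Each multiple subtracted has $v_r\geq v_r(\varphi)$. The remainder involves only $\ve_n$ with $n\geq d+1$, which gives the last inequality.
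\end{proof}

\begin{Lem}\label{bracket}
If $\varphi\in\M_k(r)$ and $\psi\in\M_\ell(r)$, then $[\varphi,\psi]_j\in\M_{k+\ell+2j}(r)$ and $v_r([\varphi,\psi]_j)\geq v_r(\varphi)+v_r(\psi)$.
\end{Lem}

\begin{proof}
We use a formal identity of Zagier \cite[Proposition 1]{Zagier}. Let $\phi$ be any $q$-series. Put $\Lambda=\theta\phi-\phi^2$, and let $\partial=\theta-\kappa\phi$ in weight $\kappa$. Define $\varphi_i$, of weight $k+2i$, by
\[
\varphi_0=\varphi,\qquad \varphi_{i+1}=\partial\varphi_i+i(i+k-1)\Lambda\varphi_{i-1},
\]
and define $\psi_i$ likewise. Then the bracket \eqref{eq-RC} is unchanged if $\theta^i\varphi$ and $\theta^i\psi$ are replaced by $\varphi_i$ and $\psi_i$.

Take $\phi=\theta w/(2w)=2V\phi_0$, where $\phi_0=(E_2-G)/12=-4q+\cdots$. The series $\theta\phi_0-\phi_0^2=-4q+\cdots$ is a modular form of weight $4$ on $\Gamma_0(2)$, so it equals $-4e^8t$. Therefore
\[
\Lambda=-16w^2\tau^2,\qquad \partial(w^{\kappa/2}\tau^n)=n\rho\, w^{\kappa/2+1}\tau^n.
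\]
Neither $\partial$ nor multiplication by $\Lambda$ decreases $v_r$, and the lemma follows.
\end{proof}

\section{The Hecke Operator $T_3$}

We first find the matrix of $T_3$ in the basis $(\ve_\nu)$.

\begin{Lem}\label{matrix}
In weight $k$ we have a finite sum $T_3\ve_\nu=\sum_s c(\nu,s)\ve_{\nu+2s}$, over integers $s$ with $\nu+2s\geq1$, where
\begin{equation}\label{eq-T3}
c(\nu,s)=3^{k-1}\sum_{u\geq0}(-1)^{u-1}9^{s-\nu-u}\,Q_u\binom{\nu-s+u-1}{u-4s-1}\in\Z_2 .
\end{equation}
Here the integers $Q_u$ are defined by
\[
Q(y)=\sum_{u\geq 0}Q_uy^u=(1+36y+216y^2)(1+8y)^{k/2-\nu+s-1}.
\]
\end{Lem}

\begin{proof}
The function $y=\eta_2\eta_6^5\eta_1^{-5}\eta_3^{-1}$ is a Hauptmodul for $\Gamma_0(6)$, with its pole at the cusp $0$. We have
\[
1+8y=\frac{\eta_2^4\eta_3^8}{\eta_1^8\eta_6^4},\qquad 1+9y=\frac{\eta_2^9\eta_3^3}{\eta_1^9\eta_6^3},
\]
since each right side has a simple pole at that cusp and no other pole. Comparing eta quotients, we find
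\[
t=\frac{y(1+9y)^3}{1+8y},\qquad\text{so}\qquad \frac{dt}{t}=\frac{1+36y+216y^2}{y(1+8y)(1+9y)}\,dy .
\]
In the same way $\ve_\nu(3z)=\ve_\nu(z)J(2z)$, where
\[
J=(1+8y)^{k/2}\left(\frac{y}{(1+8y)(1+9y)}\right)^{\nu}.
\]
Now $\ve_\nu$ is a weakly holomorphic form of weight $k$ on $\Gamma_0(8)$, and $T_3\ve_\nu$ is $3^{k-1}$ times the trace of $\ve_\nu(3z)$ from $\Gamma_0(24)$ to $\Gamma_0(8)$. Under $z\mapsto2z$, the four coset representatives become representatives of $\Gamma_0(6)\backslash\Gamma_0(2)$. Thus
\[
T_3\ve_\nu=3^{k-1}\ve_\nu\cdot V(\operatorname{Tr}J),
\]
where $\operatorname{Tr}J$ is the trace from $X_0(6)$ to $X_0(2)$. This trace has poles only at the cusps, so it is a Laurent polynomial in $t$. Since $Vt=\tau^2$, the number $3^{1-k}c(\nu,s)$ is its coefficient of $t^s$. That coefficient is the sum of the residues of
\[
Jt^{-s}\frac{dt}t=y^{\nu-s-1}(1+9y)^{-\nu-3s-1}Q(y)\,dy
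\]
at the zeros $y=0$ and $y=-1/9$ of $t$.

The series $Q$ converges $2$-adically on the closed unit disc, so the residues can be computed term by term. For the term $y^u$, their sum is the coefficient of $y^{-1}$ in the expansion at infinity of
\[
9^{-\nu-3s-1}\,y^{u-4s-2}\left(1+\frac1{9y}\right)^{-\nu-3s-1}.
\]
This gives \eqref{eq-T3}. No term with $\nu+2s\leq0$ occurs, because $T_3\ve_\nu=O(q)$.
\end{proof}

From the definition of $Q$ we read off
\begin{equation}\label{eq-Q}
Q_0=1,\qquad v(Q_1)\geq2,\qquad v(Q_u)\geq3u-3.
\end{equation}
For $s\geq1$ only $u\geq4s+1$ contributes to \eqref{eq-T3}, so $v(c(\nu,s))\geq12s$. Also $c(1,0)=12-4k$, this being the coefficient of $q^3$ in $\ve_1$. In weight $k$ we define
\[
X=\frac{T_3-(12-4k)}{8}.
\]
By the preceding estimates, $X$ acts on $\M_k(1/2)$ and
\begin{equation}\label{eq-Xnorm}
v_{1/2}(X\varphi)\geq v_{1/2}(\varphi)-3.
\end{equation}

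On odd series $X$ has a much more precise description. Put
\[
\beta_n=\frac{8^n}{n!}\,\ve_{2n+1}\qquad(n\geq0).
\]
Let $\D_k$ be the Banach space of series $\sum c_n\beta_n$ with $c_n\to0$, with valuation $v_\D=\min v(c_n)$ and unit ball $\D_k^\circ$. Since $2n\leq v(8^n/n!)\leq3n$, we have inclusions
\begin{equation}\label{eq-incl}
\M_k(3/2)^{\odd}\subset\D_k\subset\M_k(1),\qquad\text{with}\quad v_\D\geq v_{3/2},\quad v_1\geq v_\D-1.
\end{equation}

\begin{Prop}\label{shift}
The operator $X$ preserves $\D_k^\circ$, and
\[
X\beta_0\equiv0,\qquad X\beta_n\equiv\beta_{n-1}\quad(n\geq1)\pmod{2\D_k^\circ}.
\]
\end{Prop}

\begin{proof}
Let $\nu=2n+1$. For $s\neq0$ the coefficient of $\beta_{n+s}$ in $X\beta_n$ is
\begin{equation}\label{eq-entry}
8^{-s-1}\,\frac{(n+s)!}{n!}\,c(\nu,s).
\end{equation}
If $s\geq1$, its valuation is at least $9s-3>0$.

Let $s=0$. In \eqref{eq-T3} the term $u=0$ vanishes. The term $u=2$ is a multiple of $(\nu+1)Q_2$, hence of $16$, and the terms $u\geq3$ are multiples of $64$. Since $\nu+1$ is even,
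\[
c(\nu,0)\equiv3^{k-1}9^{-\nu-1}\bigl(36+4k-8(\nu+1)\bigr)\equiv3^{k-1}(36+4k)\pmod{16}.
\]
So $c(\nu,0)\equiv c(1,0)\pmod{16}$, and the coefficient of $\beta_n$ in $X\beta_n$ is even.

Finally let $s=-i$ with $1\leq i\leq n$, and put $N=4i+u-1$. The binomial coefficient in \eqref{eq-T3} is the product of the $N$ integers from $2n-3i+2$ to $2n+i+u$, divided by $N!$. At least $\lfloor N/2\rfloor$ of these integers are even, and $2n,2n-2,\dots,2n-2i+2$ are among them. The product therefore has valuation at least $\lfloor N/2\rfloor+v(n!/(n-i)!)$. On the other hand,
\[
v(N!)-\lfloor N/2\rfloor=v(\lfloor N/2\rfloor!)\leq\lfloor N/2\rfloor-1=2i-2+\lceil u/2\rceil .
\]
Hence the contribution of the $u$-th term to \eqref{eq-entry} has valuation at least
\[
i-1+v(Q_u)-\lceil u/2\rceil .
\]
By \eqref{eq-Q} this is positive unless $(i,u)=(1,0)$. The remaining term is a unit of $\Z_2$ times $\frac1n\binom{2n+1}{3}=(4n^2-1)/3$, which is again a unit of $\Z_2$.
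\end{proof}

Elements of completed tensor products will be viewed as series in two variables $q_1,q_2$. We write $X_1=X\otimes1$ and $X_2=1\otimes X$. A polynomial over $\OO$ is \emph{primitive} if it is nonzero modulo $\varpi$.

\begin{Cor}\label{onto}
If $P$ is a primitive polynomial in one variable, then $P(X)$ maps $\D_k^\circ$ onto itself. If $P$ is a primitive polynomial in two variables, then $P(X_1,X_2)$ maps the unit ball of $\D_k\widehat\otimes\D_\ell$ onto itself.
\end{Cor}

\begin{proof}
We treat two variables, the other case being the same. By completeness it suffices to prove surjectivity modulo $\varpi$. The reduction of the unit ball consists of the finite linear combinations of the $\beta_a\otimes\beta_b$. Order the pairs $(a,b)$ first by $a+b$ and then by $a$. Let $(a_0,b_0)$ be the least exponent occurring in the reduction of $P$. By Proposition \ref{shift}, $P(X_1,X_2)$ sends $\beta_{a+a_0}\otimes\beta_{b+b_0}$ to a nonzero multiple of $\beta_a\otimes\beta_b$ plus terms of smaller index. Induction on $(a,b)$ finishes the proof.
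\end{proof}

The next consequence will make our estimates uniform in $g$. Let $\mathcal A$ be the set of series $\sum c_n(8\tau^2)^n/n!$ with $c_n\in\OO$ and $c_n\to0$. It is a $\varpi$-adically complete ring, and $\D_k^\circ=\ve_1\mathcal A$ in every weight.

\begin{Cor}\label{unit}
Let $g\in H_\ell$. Then $g^{\odd}=\ve_1\gamma$ with $\gamma\in\mathcal A^\times$, and $v_{1/2}(g)\geq-1/2$.
\end{Cor}

\begin{proof}
By Lemma \ref{trunc} and \eqref{eq-incl}, $g^{\odd}$ is an eigenvector of $X$ in $\D_\ell$. Scale it to have $v_\D=0$. Its reduction is an eigenvector of the shift on finite sums, hence a multiple of $\beta_0$. Since $a_g(1)=1$, we get $g^{\odd}\in\beta_0+\varpi\D_\ell^\circ$. This proves the first assertion, and shows that $v_{1/2}(g^{\odd})=-1/2$.

For $\varphi=\sum c_n\ve_n\neq0$, let $n_r(\varphi)$ be the least $n$ with $v(c_n)-rn=v_r(\varphi)$. It is a nondecreasing function of $r$. Suppose that $v_{1/2}(g)<-1/2$. Then this minimum is attained only at even indices, and \eqref{eq-U} gives
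\[
v_1(Ug)=v_{1/2}(g)<0,\qquad n_1(Ug)=\tfrac12n_{1/2}(g).
\]
We have $a_g(2)g=Ug+2^{\ell-1}Vg$. The form $Vg$ has integral coefficients, so it is an $\OO$-linear combination of the forms \eqref{eq-basis}. Hence $v_1(2^{\ell-1}Vg)\geq\ell-1-\ell/4>0$. It follows that $a_g(2)\neq 0$ and $n_1(g)=n_1(Ug)<n_{1/2}(g)$, a contradiction.
\end{proof}

Theorems \ref{main1} and \ref{main2} will follow from the two statements below. The first holds in all weights and says that an eigenform of small slope occurs in many products and brackets. The second supplies eigenforms of small slope.

\begin{Thm}\label{thmA}
Let $h\in H_m$ have finite slope $\sigma$.
\begin{enumerate}
\item If $m=k+\ell$ and $g\in H_\ell$, then
\[
\#\{f\in H_k\colon\langle fg,h\rangle\neq0\}\geq\frac{d_k-8\sigma}{6}.
\]
\item Let $m=k+\ell+2j$ with $j\geq 0$, and put
\[
d^*=\min(d_k,d_\ell)-16j-8\sigma-2\log_2m-3 .
\]
If $d^*>0$, then
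\[
\#\{(f,g)\in H_k\times H_\ell\colon\langle[f,g]_j,h\rangle\neq0\}\geq\frac{(d^*)^2}{72}.
\]
\end{enumerate}
\end{Thm}

\begin{Thm}\label{thmB}
Let $m>m_0\geq8$ be even, and suppose that $m\equiv m_0\pmod{2^b}$ for an integer $b$ with $2^b\geq4m_0$. Then at least $m_0/10$ forms in $H_m$ have slope at most $m_0$.
\end{Thm}

\section{Proof of Theorem \ref{thmA}}

There is nothing to prove unless $8\sigma<d_k\leq m/12$, so we assume $\sigma<m/96$. Then $U$ has an eigenvalue $\alpha\in\mathcal K$ with $v(\alpha)=\sigma$ on the plane spanned by $h$ and $Vh$.

\begin{Lem}\label{lambda}
There is a nonzero continuous linear form $\lambda$ on $\M_m(1/2)$ such that $\lambda\circ U=\alpha\lambda$ and $\lambda(h')=0$ for all $h'\in H_m$ other than $h$.
\end{Lem}

\begin{proof}
Choose a nonzero linear form $\lambda_0$ on the plane of $h$ with $\lambda_0\circ U=\alpha\lambda_0$, and extend it by zero to the other summands of $S=S_m(\Gamma_0(2))$. Let $\pi$ be the projection of $\M_m(1/2)$ onto $S$ from Lemma \ref{trunc}. By that lemma and \eqref{eq-U}, the operator $U'=(1-\pi)U$ on $\ker\pi$ raises $v_{1/2}$ by at least $\lfloor m/4\rfloor/2>\sigma$. So $\alpha-U'$ has a continuous inverse on $\ker\pi$. Define $\lambda=\lambda_0$ on $S$, and $\lambda=\lambda_0\pi U(\alpha-U')^{-1}$ on $\ker\pi$. The relation $\lambda\circ U=\alpha\lambda$ is clear on $S$. For $\varphi\in\ker\pi$ we have
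\[
\lambda(U\varphi)=\lambda_0(\pi U\varphi)+\lambda(U'\varphi)=\lambda((\alpha-U')\varphi)+\lambda(U'\varphi)=\alpha\lambda(\varphi).\qedhere
\]
\end{proof}

The form $\lambda$ kills odd series, because $U$ does. We scale it so that
\[
\min_{n\geq1}\bigl(v(\lambda(\ve_{2n}))+n\bigr)=0 .
\]
Then $v(\lambda(\varphi))\geq v_{1/2}(\varphi)$ for all $\varphi$. The next lemma limits how small $\lambda$ can be on more overconvergent forms.

\begin{Lem}\label{lower}
Let $j\geq0$ be an integer and $C$ a real number. If $v(\lambda(\ve_{2n}))\geq C-3n$ for all $n>j$, then $C\leq6j+4\sigma$.
\end{Lem}

\begin{proof}
Put $A_\nu=v(\lambda(\ve_\nu))+3\nu/2$, so that $A_\nu\geq C$ for all $\nu>2j$. By \eqref{eq-U},
\[
\alpha\lambda(\ve_{2\nu})=\lambda(\ve_\nu)+\sum_{i>\nu}4^{i-\nu}z_{\nu,i}\,\lambda(\ve_i),\qquad z_{\nu,i}\in\Z .
\]
Hence $A_\nu\geq\min\bigl(A_{2\nu}-3\nu/2,\ \inf_{i>\nu}A_i\bigr)$. Descending induction, starting from $\nu=2j$, gives $A_\nu\geq C-\frac32\max(4j-\nu,0)$. In particular $A_\nu\geq C-6j$ for all $\nu\geq1$.

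Now choose $n$ with $v(\lambda(\ve_{2n}))=-n$. Then
\[
\sigma-n=v(\lambda(U\ve_{2n}))\geq v_{1/2}(U\ve_{2n})=-n/2,
\]
so $n\leq2\sigma$. Therefore $C-6j\leq A_{2n}=2n\leq4\sigma$.
\end{proof}

From now on $\pi$ denotes the projection of Lemma \ref{trunc} onto cusp forms of full level. We write $x_f$ for the eigenvalue of $X$ on an eigenform $f$.

\subsection{The case of products}
Let $Z$ be the set of $f\in H_k$ with $\langle fg,h\rangle\neq0$, and let $R=\#Z$. Choose a primitive polynomial $P$ of degree at most $R$ that vanishes at $x_f$ for all $f\in Z$. Then $P(X)S_k$ lies in the span of the eigenforms outside $Z$. By Lemma \ref{lambda},
\begin{equation}\label{eq-kill}
\lambda(g\cdot P(X)\varphi)=0\qquad\text{for all }\varphi\in S_k .
\end{equation}

Let $\Phi\in\D_k^\circ$. By Corollary \ref{onto}, $\Phi=P(X)\Psi$ for some $\Psi\in\D_k^\circ$. By \eqref{eq-incl} and Lemma \ref{trunc}, we have $v_{1/2}(\Psi-\pi\Psi)\geq(d_k-1)/2$. Using \eqref{eq-kill}, \eqref{eq-Xnorm} and Corollary \ref{unit}, we get
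\[
v(\lambda(g\Phi))=v\bigl(\lambda(g\cdot P(X)(\Psi-\pi\Psi))\bigr)\geq\frac{d_k}{2}-1-3R .
\]
For $n\geq1$ take $\Phi=\gamma^{-1}\beta_{n-1}$, with $\gamma$ as in Corollary \ref{unit}. The series $g^{\even}\Phi$ is odd, so it is killed by $\lambda$, while
\[
g^{\odd}\Phi=\frac{8^{n-1}}{(n-1)!}\,\ve_{2n}
\]
in weight $m$. Hence $v(\lambda(\ve_{2n}))\geq d_k/2-3R-3n$ for all $n\geq1$. Lemma \ref{lower} with $j=0$ gives $d_k/2-3R\leq4\sigma$, which is part (1).

\subsection{The case of brackets}
Let $Z$ be the set of pairs $(f,g)$ with $\langle[f,g]_j,h\rangle\neq0$, and put $d=\min(d_k,d_\ell)$. Let $R\geq0$ be the least integer with $(R+1)(R+2)/2>\#Z$. Then $\#Z\geq R^2/2$. By counting dimensions, there is a primitive polynomial $P$ of total degree at most $R$ that vanishes at $(x_f,x_g)$ for all $(f,g)\in Z$.

By Lemma \ref{bracket}, the bracket extends to a linear map
\[
\mathcal B\colon\M_k(1/2)\widehat\otimes\M_\ell(1/2)\longrightarrow\M_m(1/2)
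\]
that does not decrease $v_{1/2}$. It is computed by applying the differential operator in \eqref{eq-RC}, with $\theta_1^i\theta_2^{j-i}$ acting in the two variables, and then setting $q_1=q_2$. As before, $\lambda\circ\mathcal B\circ P(X_1,X_2)$ vanishes on $S_k\otimes S_\ell$.

Let $\Phi$ lie in the unit ball of $\D_k\widehat\otimes\D_\ell$. By Corollary \ref{onto}, $\Phi=P(X_1,X_2)\Psi$ with $\Psi$ in the unit ball, and $v_1(\Psi)\geq-2$ by \eqref{eq-incl}. We write
\[
1-\pi\otimes\pi=(1-\pi)\otimes1+\pi\otimes(1-\pi).
\]
Lemma \ref{trunc} then gives $v_{1/2}(\Psi-(\pi\otimes\pi)\Psi)\geq(d-3)/2$. Using \eqref{eq-Xnorm} and rescaling, we conclude that
\begin{equation}\label{eq-small}
v(\lambda(\mathcal B\Phi))\geq v_\D(\Phi)+\frac{d-3}{2}-3R\qquad\text{for all }\Phi\in\D_k\widehat\otimes\D_\ell .
\end{equation}

For $n>j$ we apply this to
\[
\Phi=w_1^{k/2}w_2^{\ell/2}\,\rho_1^{-j}\,\tau_1^{2(n-j)-1}\tau_2\,(\tau_2^2-\tau_1^2)^j,
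\]
where subscripts indicate the variable. This series is odd in each variable, so $v_\D(\Phi)\geq v_{3/2}(\Phi)\geq-3n$. In $\mathcal B\Phi$, the only terms that survive on the diagonal are those in which all $j$ derivatives fall on $(\tau_2^2-\tau_1^2)^j$. We have
\[
\theta_1^i\theta_2^{j-i}(\tau_2^2-\tau_1^2)^j\big|_{q_1=q_2}=(-1)^i\,j!\,(2w\rho\tau^2)^j.
\]
By Vandermonde's identity, it follows that
\[
\mathcal B\Phi=2^j\,j!\binom{m-2}{j}\ve_{2n}.
\]
The constant has valuation at most $2j+\log_2m$. So \eqref{eq-small} and Lemma \ref{lower} give
\[
\frac{d-3}{2}-3R-2j-\log_2m\leq6j+4\sigma .
\]
Thus $R\geq d^*/6$ and $\#Z\geq(d^*)^2/72$. This proves Theorem \ref{thmA}.

\section{Proof of Theorem \ref{thmB}}

Write $m=4\mu+2\delta$ with $\delta\in\{0,1\}$. Let $Ub_n=\sum_iu_{in}b_i$ in the basis \eqref{eq-basis} of $S_m(\Gamma_0(2))$.

\begin{Lem}\label{Umatrix}
We have $u_{in}=2^{\delta-1}16^{2i-n}B_{in}$, where $B=B(m)$ is the integer matrix of size $\mu-1$ given by
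\[
(-1)^nB_{in}=
\begin{cases}
\binom{\mu+i-2n-1}{2i-n}+\binom{\mu+i-2n}{2i-n}&\text{if }\delta=0,\\[4pt]
2\binom{\mu+i-2n-1}{2i-n}-\binom{\mu+i-2n}{2i-n}&\text{if }\delta=1.
\end{cases}
\]
Moreover, $B$ is invertible and $2B^{-1}$ has integer entries.
\end{Lem}

\begin{proof}
We have $b_n=G^\delta w^{2\mu}\tau^n\omega^{2\mu-3n}$ and $Vb_i=(VG)^\delta w^{2\mu}\tau^{2i}$. Since $VUb_n=b_n^{\even}$, the entry $u_{in}$ is the coefficient of $\tau^{2i-n}$ in $\omega^{2\mu-3n}(G/VG)^\delta$. By \eqref{eq-omega} and \eqref{eq-classical},
\[
1=\frac{\omega^{-1}+\omega}{2\rho},\qquad \frac{G}{VG}=\frac{2\omega^{-1}-\omega}{\rho}.
\]
We also have $16\tau=\omega^{-1}-\omega$ and $d\tau/\rho=-d\omega/(8\omega)$. For integers $a$ and $N\geq 0$, the substitution $\zeta=\omega^2$ therefore gives
\[
\operatorname*{Res}_{\tau=0}\frac{\omega^a\,d\tau}{\rho\,\tau^{N+1}}
=(-16)^N\operatorname*{Res}_{\zeta=1}\frac{\zeta^{(a+N-1)/2}\,d\zeta}{(\zeta-1)^{N+1}}
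=(-16)^N\binom{(a+N-1)/2}{N}.
\]
Taking $a=2\mu-3n\pm1$ and $N=2i-n$ proves the formula.

Let $W$ be the Atkin--Lehner involution. The transformation law of $\eta$ gives $t|W=2^{-12}t^{-1}$, $e^8|W=2^6e^8t$ and $G|W=-G$. Hence
\[
Wb_n=(-1)^\delta2^{6\mu-12n}b_{\mu-n}.
\]
The trace from $\Gamma_0(2)$ to $SL_2(\Z)$ is $1+Y$, where $Y=2^{1-m/2}U\circ W$. Since the index is $3$, we have $(1+Y)^2=3(1+Y)$, that is, $2Y^{-1}=Y-1$. In the basis $b_n'=256^nb_n$, the formulas above become
\[
Yb'_{\mu-n}=(-1)^\delta\sum_iB_{in}b_i'.
\]
Thus $B$ is the matrix of $Y$, up to sign and the order of the columns, and $2B^{-1}$ is integral.
\end{proof}

Now let $m_0$ and $b$ be as in Theorem \ref{thmB}. Then $m_0=4\mu_0+2\delta$ with $\mu\equiv\mu_0\pmod{2^{b-2}}$. Put $n_0=\mu_0-1$, and let $B_0$ be the upper left $n_0\times n_0$ block of $B(m)$. For an indeterminate $T$,
\[
(1+T)^{2^{b-2}}\equiv1\pmod{(4,\,T^{2^{b-3}})}.
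\]
So for $N<2^{b-3}$, the class of $\binom aN$ modulo $4$ depends only on the integer $a$ modulo $2^{b-2}$. In the block $B_0$ we have $2i-n<2\mu_0\leq2^{b-3}$. Hence $B_0\equiv B(m_0)\pmod4$, and by Lemma \ref{Umatrix} we may write $B_0=B(m_0)(1+2B')$ with $B'$ integral. Therefore $2B_0^{-1}$ has entries in $\Z_2$. It follows that $v(\det B_0)\leq n_0$. By Jacobi's formula for the minors of an inverse, it also follows that every minor of $B_0$ of size $n_0-i$ has valuation at least $v(\det B_0)-i$.

The $n_0$-th elementary symmetric function of the eigenvalues of $U$ on $S_m(\Gamma_0(2))$ is
\[
\Sigma=2^{(\delta-1)n_0}\sum_I16^{\sum_{i\in I}i}\det B(m)_I.
\]
Here $I$ runs over the subsets of $\{1,\dots,\mu-1\}$ of size $n_0$, and $B(m)_I$ is the corresponding principal submatrix. Suppose that $I$ has $r\geq1$ elements greater than $n_0$. Then $\sum_{i\in I}i\geq n_0(n_0+1)/2+r$. Expanding along the $r$ rows and the $r$ columns outside $B_0$, we see that $\det B(m)_I$ is an integral combination of minors of $B_0$ of size at least $n_0-2r$. The valuation of the term $I$ thus exceeds that of the term $\{1,\dots,n_0\}$ by at least $4r-2r>0$. Consequently
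\[
v(\Sigma)=(\delta-1)n_0+2n_0(n_0+1)+v(\det B_0)\leq n_0(2n_0+2+\delta)=\frac{n_0m_0}{2}.
\]

The eigenvalues of $U$ have nonnegative valuations, and the sum of the $n_0$ smallest valuations is at most $v(\Sigma)$. So more than $n_0/2$ eigenvalues, counted with multiplicity, have valuation at most $m_0$. Their number is therefore at least $\mu_0/2\geq m_0/10$. Since $m\geq5m_0$, we have $m_0<m/2-1$. Hence none of these eigenvalues comes from the new subspace, and the plane of a form $h\in H_m$ contributes at most one of them. When it does, $\sigma(h)$ is the valuation of that eigenvalue. This proves Theorem \ref{thmB}.

\section{Proofs of Theorems \ref{main1} and \ref{main2}}

We use the inequalities $k/12-2\leq d_k\leq k/12$.

\subsection{Products}
Call an even integer $m$ \emph{$A$-good} if there is an integer $b$ with $m/A\leq2^b\leq m/100$ such that the least nonnegative residue $m_0$ of $m$ modulo $2^b$ lies in $[2^{b-3},2^{b-2})$. The last condition says that the binary digits of $m$ in positions $b-1,b-2,b-3$ are $0,0,1$.

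Fix $N$ with $2(7/8)^N\leq\epsilon$, and put $A=2^{3N+5}$. For $2^n\leq m<2^{n+1}$ we may use any of the values $b=n-7-3i$ with $0\leq i<N$. These involve disjoint blocks of digits. So for large $n$, the proportion of even $m$ in this range that are not $A$-good is at most $(7/8)^N$. Let $\mathcal W$ be the set of sufficiently large $A$-good integers. Its lower density among the even integers is at least $1-2(7/8)^N\geq1-\epsilon$.

Let $m\in\mathcal W$, and let $H$ be the set of $h\in H_m$ with $\sigma(h)\leq m/400$. Since $m/(8A)\leq m_0\leq m/400$, Theorem \ref{thmB} gives $\#H\geq m/(80A)$. Let $m=k+\ell$ with $k\geq\ell$, and let $g\in H_\ell$. For $h\in H$ we have $8\sigma(h)\leq m/50\leq d_k/2$, as $m$ is large. By Theorem \ref{thmA}(1), there are at least $d_k\#H/12$ pairs $(f,h)\in H_k\times H$ with $\langle fg,h\rangle\neq0$.

The forms $f$ with $N(fg)<\#H/24$ account for at most $d_k\#H/24$ of these pairs, and any other $f$ accounts for at most $\#H$ of them. Hence at least $d_k/24$ forms $f$ satisfy
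\[
N(fg)\geq\frac{\#H}{24}\geq\frac{d_m}{160A}.
\]
Together with Theorem \ref{HK}, this proves Theorem \ref{main1}.

\subsection{All triples}
The number of triples of weights at most $K$ is $O(K^6)$. Choose $b$ with $K/2000<2^b\leq K/1000$. Let $k$ and $\ell$ be even integers in $[K/4,K/3]$; there are $\gg K^2$ such pairs. As $j$ runs over $0\leq j<2^{b-1}$, the weight $m=k+\ell+2j\leq K$ runs once through the even residues modulo $2^b$. So for $2^{b-4}\gg K$ values of $j$, the residue of $m$ lies in $[2^{b-3},2^{b-2})$. For each of these, Theorem \ref{thmB} gives at least $2^{b-3}/10\gg K$ forms $h\in H_m$ with $\sigma(h)\leq K/4000$. For each such $h$ and large $K$,
\[
d^*\geq\frac K{48}-\frac K{125}-\frac K{500}-2\log_2K-5\geq\frac K{100}.
\]
By Theorem \ref{thmA}(2) and Theorem \ref{HK}, there are $\gg K^2$ pairs $(f,g)\in H_k\times H_\ell$ with $L(1/2,f\times g\times h)\neq0$. Altogether we have found $\gg K^6$ distinct triples, which proves Theorem \ref{main2}.

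\section{The Expected Proportion}

For weights $k,\ell\leq m$, the root number of $L(s,f\times g\times h)$ is $+1$ exactly when $m\geq k+\ell$. The usual expectation that central values rarely vanish unless the sign forces them to takes the following form here.

\begin{conj}
Among the triples $(f,g,h)\in H_k\times H_\ell\times H_m$ with $k+\ell\leq m\leq K$, the proportion with $L(1/2,f\times g\times h)\neq0$ tends to $1$ as $K\to\infty$. The same holds for the triples with $k+\ell=m\leq K$.
\end{conj}

We do not prove this. Our constants are effective but small, because Theorem \ref{thmA} only sees forms $h$ whose slope is a small fraction of the weight. The exceptional weights in Theorem \ref{main1} come only from Theorem \ref{thmB}. They would disappear if one knew, for every large $m$, that $\gg m$ forms in $H_m$ have slope at most $m/400$. Finally, the argument is linear in $f$ and in $g$ separately, so it gives no information about the squares $f^2$.

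\end{document}
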